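\documentclass[11pt,reqno,openany]{amsbook}
\usepackage{amssymb,amsthm}
\newcommand{\mc}{\mathcal}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\eps}{\epsilon}
\newcommand{\Mbar}{\overline{\mathcal M}}
\DeclareMathOperator{\Hdg}{Hdg}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gr}{gr}
\numberwithin{section}{chapter}
\newtheorem{thmintro}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Motivic Local Systems that are not Smooth Motives}
\author{Claude}
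\date{Autonomous unpublished manuscript}

\begin{abstract}
Levine's category of smooth motives over a base is generated by the smooth projective schemes over that base. Its objects are dualizable and realize to local systems. We show that it does not contain all dualizable motives, even with rational coefficients and over a smooth complex surface. We also construct a local system of geometric origin on a smooth projective surface which occurs in no smooth projective family over that surface. The obstruction is a new property of smooth projective families: their Higgs fields at different points of a rational curve commute. This is proved by lifting Gromov--Witten correspondences to a derived thickening of the curve. An explicit hypergeometric motive violates this property.
\end{abstract}

\maketitle
\tableofcontents

\chapter*{Introduction}

Over a field of characteristic zero, Voevodsky's geometric motives are generated by smooth projective varieties, and Bondarko \cite{Bo} used this to present them by a DG category of correspondences. Levine \cite{Le} carried the construction over to a smooth base $S$. His category $SmMot_{gm}(S)$ of smooth motives embeds in the category $DM(S)$ of Cisinski--D\'eglise \cite{CD}, as the thick subcategory generated by the Tate twists of smooth projective $S$-schemes. For semi-local $S$ in characteristic zero, Banerjee gave it an integral tensor structure \cite{Ba1} and showed that the embedding respects it \cite{Ba2}. The questions at the end of \cite{Ba1}, on duality and on realization in local systems, treat smooth motives as the motivic counterpart of local systems.

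Every smooth motive is dualizable in $DM(S)$. The basic question is the converse: do smooth projective $S$-schemes account for all motivic local systems on $S$? It has a form which does not mention motives. A complex local system on a smooth variety is \emph{of geometric origin} if, over some dense open subset, it is a subquotient of $R^nf_*\C$ for a smooth projective morphism $f$ (see \cite{Li} for a survey). Can one always take the open subset to be the whole variety? One can for local systems coming from $H^1$, by using abelian schemes \cite[4.4.3]{De1}; for Artin motives, see \cite[\S5]{Tu}. To our knowledge neither form of the question had been settled in general. A counterexample has to exclude families of every dimension and type, in every cohomological degree. We prove that both answers are negative.

\begin{thmintro}\label{intA}
There are a smooth projective complex surface $T$ and an irreducible local system $\mathbb V$ of geometric origin on $T$ which is not a subquotient of $R^nf_*\C$ for any smooth projective morphism $f:\mc X\to T$ and any $n$. The same holds on every smooth projective surface birational to $T$.
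\end{thmintro}

\begin{thmintro}\label{intB}
With rational coefficients, there are a smooth quasi-projective complex surface $T_0$ and a dualizable object $M$ of $DM(T_0)$ which is not in $SmMot_{gm}(T_0)$. Moreover, $M$ is a Chow motive over $T_0$: it is a summand of $p_*\Q$ for a projective morphism $p$ from a smooth variety.
\end{thmintro}

Both examples come from the middle cohomology of the surfaces
\[
w^9=\frac ab\,(1-a)^2(1-b)^2\Big(1-\frac{xb}{a^2}\Big)^2\Big(1-\frac{ya}{b^2}\Big)^2,
\]
with parameters $x,y$. The obstruction is the following general theorem. For a tangent vector $\xi$ of the base, $\theta_\xi$ denotes the Higgs field, that is, contraction with the Kodaira--Spencer class of $\xi$.

\begin{thmintro}\label{intC}
Let $\mc X\to T$ be a smooth projective morphism of smooth quasi-projective complex varieties, and let $g:\PP^1\to T$ be a morphism. Identify the cohomology of the fibres along $g$ by parallel transport. Then $\theta_\xi\theta_\eta=\theta_\eta\theta_\xi$ for all tangent vectors $\xi$ of $T$ at $g(0)$ and $\eta$ of $T$ at $g(\infty)$.
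\end{thmintro}

For two vectors at the same point this is the integrability of the Gauss--Manin connection. For different points it is not a consequence of Hodge theory, as our example shows. The argument has two parts:
\begin{itemize}
\item The vectors $\xi,\eta$ extend $g$ to a derived thickening of $\PP^1$. We show that $[\theta_\xi,\theta_\eta]$ obstructs the extension of cohomology classes from a fibre to the thickened family, and that Gromov--Witten correspondences nevertheless extend all of them.
\item We extend the hypergeometric motive above to a dualizable motive on a neighbourhood of the vertex of the cone over the twisted cubic. Its periods show that its Higgs fields do not commute along the exceptional curve of the resolution.
\end{itemize}

The main outside input is the invertibility of the Seidel operator \cite{Se,LMP,Mc}. It was used to extend classes from a fibre to the total space in \cite{LMP,Mc}, and with torsion coefficients in \cite{AMS,BPX}. We combine it with the principle behind semiregularity \cite{Bl,Pr}, that the class of a cycle which deforms remains a Hodge class. Lemma~\ref{glue} is an instance of the description of period maps by Cartan homotopies \cite{FM}. The example is an Euler integral in the sense of \cite{GKZ}, and the use of a unitary Galois conjugate to exclude cusps is familiar from arithmetic groups (compare \cite{DM}).

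Chapter~1 collects the results we quote. Theorem~\ref{intC} is proved in Chapter~2, and the example is studied in Chapter~3. Chapter~4 contains the proofs of Theorems~\ref{intA} and~\ref{intB}.

\chapter{Motives and Hodge cohomology}

\section{Preliminaries}
We work over $\C$, and varieties are quasi-projective.

\subsection{Motives}
We write $DM(S)$ for Beilinson motives with rational coefficients \cite{CD}. They have the six operations, localization and \'etale descent, and on smooth varieties they agree with rational motives with transfers. For smooth $f$, the left adjoint of $f^*$ is $f_\sharp$. For $S$ smooth, we identify $SmMot_{gm}(S)$ with the thick subcategory generated by the objects $f_\sharp\Q(n)$, with $f$ smooth and projective \cite{Le}. The Betti realization is a tensor functor and commutes with the six operations on constructible objects \cite{Ay}. In particular, it sends dualizable motives to complexes with locally constant cohomology.

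\subsection{Higgs fields}
Let $V$ be a polarizable complex variation of Hodge structure on a smooth variety $T$. A tangent vector $\xi$ at $t$ defines $\theta_\xi=\gr_F\nabla_\xi\in\End(\gr_FV_t)$. For $g:\PP^1\to T$ the variation $g^*V$ is constant, by the theorem of the fixed part. Hence the operators $\theta_\xi$ at all points $g(z)$ act on one vector space.

\begin{dfn}
We say that $V$ \emph{commutes along} $g$ if any two of these operators commute.
\end{dfn}

\begin{lem}\label{const}
Each irreducible constituent of the local system $V$ underlies a polarizable complex variation, unique up to shifting the indices. The variation $V$ commutes along $g$ if and only if all its constituents do.
\end{lem}
\begin{proof}
The first assertion is \cite[Proposition~1.13]{De2}, which also gives an isomorphism of variations $V\cong\bigoplus V_i\otimes H_i$, with $V_i$ irreducible and $H_i\neq0$ constant. The Higgs field of $V$ is then $\bigoplus\theta^{V_i}\otimes1$.
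\end{proof}

\subsection{Derived schemes}
For a quasi-compact separated derived scheme $X$ with cotangent complex $L_X$, put
\[
\Hdg(X)=\bigoplus_{p\ge0,\ q\in\mathbb Z}H^q(X,\Lambda^pL_X).
\]
This is a graded-commutative algebra for the degree $p+q$, and the de Rham differential $d$ acts on it as a derivation of bidegree $(1,0)$. Both are functorial, and there is a K\"unneth isomorphism. If $X$ is a smooth projective variety, then $\Hdg(X)=H^*(X,\C)$ and $d=0$.

A perfect complex $K$ has a Chern character $\ch_p(K)\in H^p(X,\Lambda^pL_X)$, given by the traces of the powers of its Atiyah class \cite{Il,STV}. It commutes with pull-back. On smooth projective varieties it is the usual one, up to a non-zero constant in each degree.

We shall use the derived point
\[
B=B_1\times B_2,\qquad B_i=\spec\C[\eps_i],\qquad\deg\eps_i=-1.
\]
Thus $X\times B_i$ is the trivial square-zero extension of $X$ by $\mc O_X[1]$. The algebra $\Hdg(B)$ is free graded-commutative on the odd elements $\eps_1,\eps_2$ and the even elements $d\eps_1,d\eps_2$.

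\section{Gromov--Witten correspondences}
Let $Y\to\PP^1$ be smooth and projective with connected fibres, and let $i:F\to Y$ be a fibre. For $\beta\in H_2(Y,\mathbb Z)$, the stack of two-pointed stable maps of genus zero has an evaluation map $ev:\Mbar_{0,2}(Y,\beta)\to Y\times Y$. Put
\[
\Gamma_\beta=(i\times i)^*ev_*[\Mbar_{0,2}(Y,\beta)]^{vir}\in H^*(F,\C)\otimes H^*(F,\C).
\]

\begin{thm}[Seidel, Lalonde--McDuff--Polterovich, McDuff]\label{seidel}
There is no proper subspace $H'\subset H^*(F,\C)$ such that $\Gamma_\beta\in H^*(F,\C)\otimes H'$ for all $\beta$.
\end{thm}

Indeed, a K\"ahler form makes $Y$ a Hamiltonian fibration over $S^2$. The invariants $\langle i_*a,i_*b\rangle_{0,\beta}$, for $a,b\in H_*(F)$ and $\beta$ of degree one over $\PP^1$, are the matrix coefficients of the Seidel operator on the quantum homology of $F$. This operator is invertible \cite[\S2.1]{Mc}. So for each $a\ne0$ one of these invariants is non-zero, which is the statement above. The symplectic and algebraic invariants agree by \cite{LT,Si}.

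\chapter{Higgs fields along rational curves}

\section{Extending classes from a fibre}

\begin{prop}\label{lift}
Let $\mc Y\to\PP^1\times B$ be a smooth proper morphism of derived schemes. Let $Y\to\PP^1$ be its restriction to $\spec\C\to B$, and let $F$ be the fibre of $Y$ over $1$. Suppose that
\begin{enumerate}
\item some closed embedding $Y\to\PP^N$ extends to $\mc Y$;
\item the inclusion $F\to Y$ extends to a $B$-morphism $F\times B\to\mc Y$.
\end{enumerate}
Then $\Hdg(\mc Y)\to\Hdg(F)$ is surjective.
\end{prop}
\begin{proof}
We may assume that $Y$ is connected. Then so is $F$, since $\PP^1$ is simply connected. Fix $\beta$, of degree $e$ in $\PP^N$.

Let $\mathfrak M$ be the smooth stack of two-pointed prestable curves of genus zero, with universal curve $q:\mathfrak C\to\mathfrak M$. The derived stack of $B$-morphisms $\varphi$ from the fibres of $q$ to $\mc Y$ is algebraic over $\mathfrak M\times B$, with relative tangent complex $Rq_*\varphi^*\mc T_{\mc Y/B}$ \cite{HP,STV}. This complex has amplitude $[0,1]$, so the stack is quasi-smooth over $B$. Let $\mc M$ be the open substack of stable maps of class $\beta$. Its fibre over $\spec\C$ is the derived enhancement of $\Mbar_{0,2}(Y,\beta)$ which induces the usual virtual class \cite{STV}. The classical truncation of $\mc M$ is also $\Mbar_{0,2}(Y,\beta)$.

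By (1) there is a morphism $\mc M\to\Mbar_{0,2}(\PP^N,e)$ which is a closed embedding on truncations. The target is unobstructed. It is a smooth connected Deligne--Mumford quotient stack with projective coarse space, so it has a finite flat cover by a smooth projective scheme $P$ \cite[Theorem~2.1]{KV}, say of degree $\delta>0$. The pull-back $\mc N$ of $\mc M$ to $P$ is a derived scheme, quasi-smooth over $B$, with projective truncation.

As $\mc Y\times_B\mc Y$ is smooth over $B$, the morphism $ev:\mc N\to\mc Y\times_B\mc Y$ is proper and quasi-smooth. Therefore $K=Rev_*\mc O_{\mc N}$ is perfect, and its formation commutes with base change \cite{To}. Let $\mc N_0$ be the fibre of $\mc N$ over $\spec\C$. The virtual Riemann--Roch theorem \cite{CK,FG,Kh} gives
\[
\ch(K|_{Y\times Y})\cdot\mathrm{td}(Y\times Y)=ev_*\big(\mathrm{td}(\mc T_{\mc N_0})\cap[\mc N_0]^{vir}\big).
\]
Put $c=2\dim Y-\operatorname{vdim}\mc N_0$. We may assume $c\ge0$, since otherwise $\Gamma_\beta=0$. The terms of lowest codimension give
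\[
\ch_c(K|_{Y\times Y})=\delta\cdot ev_*[\Mbar_{0,2}(Y,\beta)]^{vir}.
\]

By (2) we may pull $K$ back to $(F\times B)\times_B\mc Y=F\times\mc Y$. Its class $\ch_c$ lies in $\Hdg(F)\otimes\Hdg(\mc Y)$ and restricts to a non-zero multiple of $\Gamma_\beta$. Thus $\Gamma_\beta\in\Hdg(F)\otimes H'$, where $H'$ is the image of $\Hdg(\mc Y)$. Now apply Theorem~\ref{seidel}.
\end{proof}

\section{A derived thickening of the curve}\label{sec:thick}
Let $f:\mc X\to T$, $g$, $\xi$, $\eta$ be as in Theorem~\ref{intC}. Let $Y=\mc X\times_T\PP^1$, let $F$ be its fibre over $1$, and put $H=H^*(F,\C)$. Write
\[
U_0=\spec\C[z],\qquad U_\infty=\spec\C[z^{-1}],\qquad U=U_0\cap U_\infty .
\]

\begin{lem}\label{LH}
For $U'=U_0,U_\infty,U$ there are isomorphisms of differential graded algebras $\Hdg(Y_{U'})\cong\Omega^\bullet(U')\otimes H$, compatible with restriction. On the fibres they induce parallel transport.
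\end{lem}
\begin{proof}
The map $H^*(Y,\C)\to H$ is onto \cite[4.1.1]{De1}. By the Leray--Hirsch theorem, its kernel is generated by the class of a fibre. This class vanishes in $\Hdg(Y_{U'})$, because $H^1(U',\Omega^1)=0$. We obtain an algebra map $H\to\Hdg(Y_{U'})$ with $d$-closed image. It induces parallel transport to each fibre, so it trivializes the relative Hodge bundles. Hence $\Omega^\bullet(U')\otimes H\to\Hdg(Y_{U'})$ is an isomorphism, by the five lemma applied to
\[
0\to\Omega^1_{U'}\otimes\Omega^{p-1}_{Y_{U'}/U'}\to\Omega^p_{Y_{U'}}\to\Omega^p_{Y_{U'}/U'}\to0.\qedhere
\]
\end{proof}

Extend $\xi$ to a section $\tilde\xi$ of $g^*\mc T_T$ over $U_0$, and $\eta$ to a section $\tilde\eta$ over $U_\infty$. On $U$ put
\[
\nu_1=z^{-1}\tilde\xi,\qquad \nu_2=z\,\tilde\eta .
\]
The space of extensions of $g|_U$ to $U\times B_i$ is $\mathrm{Map}(g^*\Omega^1_T,\mc O_U[1])$, whose fundamental group is $\Gamma(U,g^*\mc T_T)$. So $\nu_i$ defines a homotopy $h_i$ from $g\circ pr:U\times B_i\to T$ to itself, constant on $U$. Take the map $g\circ pr$ on each of $U_0\times B$, $U\times B$ and $U_\infty\times B$. Glue the first to the second by $h_1$, and the third to the second by $h_2$. This defines a morphism $\PP^1\times B\to T$ extending $g$. Put
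\[
\mc Y=\mc X\times_T(\PP^1\times B).
\]

The family $\mc Y$ is trivialized over each of the three open sets. The trivializations are related by automorphisms $\phi_1,\phi_2$ of $Y_U\times B$ over $U\times B$, where $\phi_i$ is induced by $h_i$ and is pulled back from $B_i$. Thus, if $s\in\Hdg(Y_U\times B)$ is the restriction of a class on $\mc Y$, then
\begin{equation}\label{extends}
\phi_1^*s\ \text{ extends to }Y_{U_0}\times B,\qquad
\phi_2^*s\ \text{ extends to }Y_{U_\infty}\times B.
\end{equation}

Let $\mathfrak n_i\subset\Hdg(B)$ be the ideal $(\eps_i,d\eps_i)$, and put
\[
\mc A(U')=\Omega^\bullet(U')\otimes\Hdg(B)/(\mathfrak n_1^2+\mathfrak n_2^2)\otimes H.
\]
By Lemma~\ref{LH}, this is a quotient differential graded algebra of $\Hdg(Y_{U'}\times B)$.

\begin{lem}\label{glue}
On $\mc A(U)$ we have $\phi_i^*=1+d(\eps_i\Theta_i)$, where $\Theta_i=\pm\theta_{\nu_i}\in\mc O(U)\otimes\End(H)$.
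\end{lem}
\begin{proof}
We drop the index $i$. The map $\phi^*$ is linear over $\Hdg(U\times B)$, so it suffices to compute it on $a\in H$. Write
\[
\phi^*a=a+d\eps\cdot\iota(a)+\eps\cdot\lambda(a),\qquad\iota(a),\lambda(a)\in\Omega^\bullet(U)\otimes H .
\]
Since $\phi^*a$ is closed, $\lambda(a)=-d\iota(a)$. Hence $\phi^*a=a+d(\eps\,\iota(a))$, and it remains to identify $\iota$.

The map $pr\circ\phi$ is a retraction onto $Y_U$ of its square-zero extension by $\mc O[1]$, over $U$. It is classified by a morphism $\kappa:\Omega^1_{Y_U/U}\to\mc O[1]$. Along $Y_U$, the induced map of cotangent complexes is $(1,\kappa):\Omega^1_{Y_U}\to\Omega^1_{Y_U}\oplus\mc O[1]$. Taking exterior powers shows that $\iota$ is contraction with $\kappa$.

By construction, $pr\circ\phi$ and $pr$ become homotopic as maps to $\mc X$, by a homotopy lying over $h$. In terms of derivations, $\kappa$ has a null-homotopy on $\Omega^1_{\mc X}|_{Y_U}$ whose restriction to $f^*\Omega^1_T$ differs from the tautological one by $\nu$. So, up to sign, $\kappa$ is the composite
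\[
\Omega^1_{\mc X/T}|_{Y_U}\longrightarrow f^*\Omega^1_T[1]|_{Y_U}\xrightarrow{\ \nu\ }\mc O[1],
\]
which is the Kodaira--Spencer class of $\nu$. Therefore $\iota=\Theta+dz\cdot\Theta'$, where $\Theta=\pm\theta_\nu$ and $\Theta'\in\mc O(U)\otimes\End(H)$ has degree $-1$.

Let $\ell\in H^2$ be the class of an ample line bundle on $\mc X$. It is pulled back from $\mc X$, so $\phi^*\ell=\ell$, and $\Theta'$ commutes with multiplication by $\ell$. Let $n=\dim F$ and let $a$ be primitive of degree $m\le n$. Then $\Theta'a$ has degree $m-1$ and is killed by $\ell^{\,n-m+1}$, so it is zero by the hard Lefschetz theorem. By the Lefschetz decomposition, $\Theta'=0$.
\end{proof}

\section{The commutation theorem}

\begin{proof}[Proof of Theorem~\ref{intC}]
The family $\mc Y$ of \S\ref{sec:thick} maps to the quasi-projective variety $\mc X\times\PP^1$, in which $Y$ is closed, and it is trivial over $1\in U$. So Proposition~\ref{lift} applies. Let $a\in H$, extend it to $\Hdg(\mc Y)$, and let $s\in\mc A(U)$ be the image of this extension. Then $s\equiv a$ modulo $\mathfrak n_1+\mathfrak n_2$.

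After changing the signs of $\xi$ and $\eta$ if necessary, $\Theta_1=z^{-1}\theta_\xi+\Theta_1^+$ and $\Theta_2=z\theta_\eta+\Theta_2^+$, with $\Theta_1^+$ regular on $U_0$ and $\Theta_2^+$ regular on $U_\infty$. Put
\[
G_1=1+d(\eps_1z^{-1})\,\theta_\xi,\qquad G_2=1+d(\eps_2z)\,\theta_\eta .
\]
Since $\mathfrak n_i^2=0$, Lemma~\ref{glue} gives $G_i=(1-d(\eps_i\Theta_i^+))\,\phi_i^*$. By \eqref{extends}, $G_1s\in\mc A(U_0)$ and $G_2s\in\mc A(U_\infty)$. But $G_2$ is regular on $U_0$ and $G_1$ is regular on $U_\infty$, so
\[
G_2G_1s\in\mc A(U_0),\qquad G_1G_2s\in\mc A(U_\infty).
\]
In particular, the coefficient of $dz/z$ vanishes in both elements. Their difference is
\begin{align*}
(G_1G_2-G_2G_1)s&=d(\eps_1z^{-1})\,d(\eps_2z)\,[\theta_\xi,\theta_\eta]\,a\\
&=\Big(d\eps_1\,d\eps_2+(\eps_1d\eps_2-\eps_2d\eps_1)\frac{dz}{z}\Big)[\theta_\xi,\theta_\eta]\,a .
\end{align*}
The element $\eps_1d\eps_2-\eps_2d\eps_1$ is non-zero modulo $\mathfrak n_1^2+\mathfrak n_2^2$. Hence $[\theta_\xi,\theta_\eta]a=0$.
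\end{proof}

\begin{cor}\label{obstruction}
Let $f:\mc X\to T$ be smooth and projective, with $T$ a smooth variety. Every irreducible subquotient of $R^nf_*\C$ commutes along every $g:\PP^1\to T$.
\end{cor}
\begin{proof}
Any two distinct points of $\PP^1$ can be moved to $0,\infty$, and Higgs fields at the same point commute. So $R^nf_*\C$ commutes along $g$, and Lemma~\ref{const} applies.
\end{proof}

\chapter{A hypergeometric motive}

\section{The toric model}
Consider the cone $\spec\C[u^3,u^2v,uv^2,v^3]$ over the twisted cubic, with vertex $o$, and put $x=u^{54}$, $y=v^{54}$. Let $S$ be the open subset on which
\[
(x-1)(y-1)(x^2y-1)(xy^2-1)\ne0,
\]
and let $S^\times\subset S$ be the subset where $xy\neq0$. Let $T_0\to S$ be the blow-up of $o$. It is a smooth surface, with exceptional curve $Z\cong\PP^1$.

Let $G=\Gm^2$, with coordinates $a_1,a_2$. On $G\times S^\times$ put
\[
a_3=\frac{xa_2}{a_1^2},\qquad a_4=\frac{ya_1}{a_2^2},\qquad\Phi=\frac{a_1}{a_2}\prod_{i=1}^4(1-a_i)^2 .
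\]
Let $p,q,r,s$ be the orders of $a_1,a_2,x,y$ along a real cocharacter. The orders of the $a_i$ are
\[
\ell_1=p,\qquad\ell_2=q,\qquad\ell_3=r+q-2p,\qquad\ell_4=s+p-2q.
\]
The hyperplanes $\ell_i=0$ cut the region $r,s\ge0$ into a fan. Let $W\to S$ be the part over $S$ of the corresponding toric variety. The $a_i$ define a finite morphism $W\to(\PP^1)^4\times S$, so $W$ is projective over $S$. The relations
\[
a_1^2a_2^{-1}a_3=x,\quad a_1^{-1}a_2^2a_4=y,\quad a_1^3a_3^2a_4=x^2y,\quad a_2^3a_3a_4^2=xy^2
\]
show that at most two of the $a_i$ equal $1$ at any point of $W$.

For each pair $I\subset\{1,2,3,4\}$ there are unique monomials $c_1,\dots,c_4$ in $u,v$ with $c_3=xc_2/c_1^2$, $c_4=yc_1/c_2^2$ and $c_i=1$ for $i\in I$. Let $n_I$ be the product of those $c_k$ which have negative exponents, and put
\[
m_I=u^3\Big(\frac{c_2}{c_1n_I^2}\Big)^{1/9},\qquad m'_I=\frac{u^3v^3}{m_In_I}.
\]
The values are as follows.
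\begin{equation}\label{table}
\begin{array}{c|cccc|cc}
I&c_1&c_2&c_3&c_4&m_I&m'_I\\ \hline
12&1&1&u^{54}&v^{54}&u^3&v^3\\
13&1&u^{-54}&1&u^{108}v^{54}&u^9&u^{48}v^3\\
14&1&v^{27}&u^{54}v^{27}&1&u^3v^3&1\\
23&u^{27}&1&1&u^{27}v^{54}&1&u^3v^3\\
24&v^{-54}&1&u^{54}v^{108}&1&u^3v^{18}&v^{39}\\
34&u^{36}v^{18}&u^{18}v^{36}&1&1&uv^2&u^2v
\end{array}
\end{equation}
All $m_I$ and $m'_I$ are regular on $S$. For $k\notin I$, one of $c_k^{\pm1}$ is regular on $S$ and vanishes at $o$. So the locus $\{\ell_i=0,\ i\in I\}$ is a single cone of the fan. Its chart $W_I\subset W$ is the open set on which both $a_i$, $i\in I$, are units, and the coordinates $a_1/c_1$, $a_2/c_2$ identify $W_I$ with $G\times S$. Define
\[
\mc U=\bigcup_IW_I\smallsetminus\bigcup_i\{a_i=1\},\qquad j:\mc U\to W,\qquad\pi:\mc U\to S.
\]
The morphism $\pi$ is smooth. Its fibre over $o$ is the disjoint union of six surfaces $U_I\subset W_I$.

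On $\mc U\cap W_I$, each $1-a_k$ is a unit, or is $c_k$ times a unit if $c_k$ has negative exponents. Hence
\begin{equation}\label{unit}
\Phi=(u^3/m_I)^9\,\Phi_I
\end{equation}
with $\Phi_I$ a unit. In the coordinates of $W_I$, the units $\Phi_I$ and $n_I^{-1}\prod(1-a_i)$ depend on the point of $S$ only through the two regular functions $c_k^{\pm1}$, $k\notin I$. By \eqref{unit}, the equation $w^9=\Phi$ defines an \'etale $\mu_9$-torsor $\widetilde{\mc U}\to\mc U$.

\section{Dualizability}
In this section motives have coefficients in $\Q(\zeta_9)$. For a torsor $w^9=\psi$, let $\mc L(\psi)$ be the summand of the direct image of the unit object on which $\mu_9$ acts as it does on $w^{-1}$. This object is invertible and multiplicative in $\psi$. If $9\nmid e$, the image of $\mc L(t^e)$ under $(\Gm\to\spec\C)_\sharp$ is zero, because $t\mapsto t^9$ induces an automorphism of the rational motive of $\Gm$. Put $\mc L=\mc L(\Phi)$, an object on $\mc U$.

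\begin{lem}\label{equiv}
Let $\jmath:A^\circ\to A$ be a $\Gm$-equivariant open immersion, with action map $\alpha$. Let $N$ be a motive on $A^\circ$ with $\alpha^*N\cong\mc L(t^e)\boxtimes N$ and $9\nmid e$. Then $\jmath_*N$ restricts to zero on any subscheme $D$ of fixed points.
\end{lem}
\begin{proof}
Smooth base change gives $\alpha^*\jmath_*N\cong\mc L(t^e)\boxtimes\jmath_*N$. So the restriction $N_D$ satisfies $pr^*N_D\cong\mc L(t^e)\boxtimes N_D$ on $\Gm\times D$. Apply $pr_\sharp$. The right side gives zero, and the left side gives an object with summand $N_D$.
\end{proof}

\begin{prop}\label{clean}
Let $k$ be prime to $3$. After any base change $S'\to S$ of finite type, and for every motive $N$ on $S'$, the map
\[
j_!(\mc L^k\otimes\pi^*N)\longrightarrow j_*(\mc L^k\otimes\pi^*N)
\]
is an isomorphism.
\end{prop}
\begin{proof}
By localization, it suffices to show that the target vanishes on each $W_I\smallsetminus\mc U$ and on each torus orbit outside $\bigcup W_I$. The local models below are defined over $S$, so we may pull them back to $S'$.

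Consider a point of $W_I\smallsetminus\mc U$. If only $a_i$ equals $1$ there, then $1-a_i$ is part of a system of \'etale coordinates over $S$, since near the point $a_i$ is a non-trivial character of $G$ times a unit on $S$. If $a_i$ and $a_l$ equal $1$, the point lies in $W_{il}$, where $1-a_i$ and $1-a_l$ are \'etale coordinates. Thus, up to an invertible factor which extends over the point, $(\mc U,\mc L)$ is locally the \'etale pull-back of $(\{t_1\ne0\},\mc L(t_1^2))$ or of $(\{t_1t_2\ne0\},\mc L(t_1^2t_2^2))$ from $\A^2\times S$. Apply Lemma~\ref{equiv} to the scaling of $t_1$, and in the second case also of $t_2$, with $e=2k$.

Now let $O$ be an orbit outside $\bigcup W_I$, with cone $\tau$ and affine chart $A$. At most one of the $\ell_l$ vanishes on $\tau$. Choose $i$ such that $\ell_l|_\tau\ne0$ for all $l\ne i$. Let $d_i$ be the following cocharacter of $G$, which fixes $a_i$:
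\begin{equation}\label{dirs}
\begin{array}{c|c|c}
i&d_i&(\ell_1,\ell_2,\ell_3,\ell_4)(d_i)\\ \hline
1&(0,1)&(0,1,1,-2)\\
2&(1,0)&(1,0,-2,1)\\
3&(1,2)&(1,2,0,-3)\\
4&(2,1)&(2,1,-3,0)
\end{array}
\end{equation}
The span of $\tau$ is cut out by some of the forms $r,s,\ell_i$, so it contains $d_i$. Hence $d_i$ acts on $A$ over $S$ and fixes $O$ pointwise. It preserves $A^\circ=(A\cap\bigcup W_I)\smallsetminus\{a_i=1\}$.

For $l\ne i$, one of $a_l^{\pm1}$ is regular on $A$ and vanishes on $O$; call it $b_l$. Let $J$ be the set of $l\neq i$ with $b_l=a_l^{-1}$. Then
\[
\Phi=\Psi\prod_{l\ne i}(1-b_l)^2,\qquad\Psi=\frac{a_1}{a_2}(1-a_i)^2\prod_{l\in J}a_l^2 .
\]
The functions $\Psi$ and $\Phi$ have the same orders along the toric divisors of $A$. By \eqref{unit}, $\Psi$ is a ninth power times a unit on each $A^\circ\cap W_I$, so $\mc L(\Psi)$ is defined on $A^\circ$. Near $O$, the open sets $A^\circ$ and $\mc U$ coincide, and $\mc L(\Psi)$ differs from $\mc L$ by an invertible factor which extends over $O$.

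Under $d_i$, the function $\Psi$ has weight $e_0=\pm1+2\sum_{l\in J}\ell_l(d_i)$. By \eqref{dirs}, $e_0$ is odd and $|e_0|\le7$. So $9\nmid ke_0$, and Lemma~\ref{equiv} applies again.
\end{proof}

\begin{cor}\label{dual}
After any base change $S'\to S$ of finite type, $\pi_!\mc L^k\to\pi_*\mc L^k$ is an isomorphism, and this object is dualizable.
\end{cor}
\begin{proof}
As $W$ is proper over $S$, Proposition~\ref{clean} and the projection formula show that
\[
\pi_!\mc L^k\otimes N\longrightarrow\pi_*(\mc L^k\otimes\pi^*N)=\underline{\mathrm{Hom}}(\pi_\sharp\mc L^{-k},N)
\]
is an isomorphism for all $N$. Taking $N$ to be the unit object gives the first assertion. For general $N$, it then says that $\pi_\sharp\mc L^{-k}$ is dualizable with dual $\pi_*\mc L^k$.
\end{proof}

\section{The Hodge filtration}\label{sec:hodge}
Let $\tilde\pi:\widetilde{\mc U}\times_ST_0\to T_0$ be the projection. Define $M\in DM(T_0)$ as the summand of $\tilde\pi_!\Q$ on which $\mu_9$ acts through its primitive characters. After extension of scalars it is the sum of the $\pi_!\mc L^k$, $k\in(\mathbb Z/9)^\times$, so it is dualizable. Extend $\tilde\pi$ to a projective morphism $p$ from a smooth variety. The composite $\tilde\pi_!\Q\to p_*\Q\to\tilde\pi_*\Q$ is an isomorphism on the primitive parts, by Corollary~\ref{dual}. Hence $M$ is a summand of $p_*\Q$.

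By Corollary~\ref{dual} over $S$, the Betti realization of $\pi_!\mc L^k$ has locally constant cohomology. By the same corollary over a point, $H_c^*(\mc U_t,\mc L^k)=H^*(\mc U_t,\mc L^k)$ for every $t\in S$. For $t\in S^\times$ the fibre is a smooth affine surface, so only degree $2$ occurs. This fibre is the complement in $G$ of four copies of $\Gm$, which meet pairwise in $1+1+2+2+1+3=10$ distinct points. So its Euler characteristic is $10$, and
\[
V^{(k)}=R^2\pi_!\mc L^k=R^2\pi_*\mc L^k
\]
is a local system of rank $10$ on $S$. We take it with complex coefficients, and use the same name for its pull-back to $T_0$.

The $V^{(k)}$ are Galois conjugate. Their sum is the complexification of the local system $V_\Q$ realizing $M$. Over a dense open set, $V_\Q$ is a sub-variation of Hodge structure of $R^2p_*\Q$. Since the local system extends to $T_0$, so does the polarized variation \cite[\S9]{Gr}, \cite[\S4]{Sc}. Poincar\'e duality on the fibres of $\pi$ is a flat perfect pairing $\langle\ ,\ \rangle$ of $V^{(k)}$ with $V^{(-k)}$, for which $F^2$ is orthogonal to $F^1$.

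Put $\Omega=d\log a_1\wedge d\log a_2$.

\begin{lem}\label{L2}
Let $0<\mu<1$, and suppose that
\[
|\gamma|,\ |\delta|<2\mu,\qquad|\gamma+2\delta|,\ |2\gamma+\delta|<3\mu .
\]
Then $a_1^\gamma a_2^\delta\prod(1-a_i)^{-\mu}\,\Omega$ is square integrable on $\mc U_t$ for $t\in S^\times$.
\end{lem}
\begin{proof}
Take a smooth toric compactification of $G$ whose rays include the $\pm d_i$. The complement of $\mc U_t$ in it has normal crossings. Along $a_i=1$ the form is square integrable because $\mu<1$. Along the divisor of a ray $d$, the form $\Omega$ has a simple pole, and its coefficient has order
\[
\gamma\ell_1(d)+\delta\ell_2(d)+\mu\sum_l\max(0,-\ell_l(d)).
\]
We need this to be positive. It is linear between consecutive rays $\pm d_i$. By \eqref{dirs}, its positivity on these eight rays is the hypothesis.
\end{proof}

A square integrable holomorphic $2$-form on $\widetilde{\mc U}_t$ extends to a smooth compactification. So its class lies in $F^2H^2(\widetilde{\mc U}_t)$, and is non-zero if the form is \cite[\S3.2]{De1}.

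\begin{prop}\label{semisimple}
Every element of the monodromy group of $V_\Q$ is semisimple.
\end{prop}
\begin{proof}
Take $\mu=8/9$, and let $(9\gamma,9\delta)$ be one of
\begin{gather*}
(-13,4),\ (-13,13),\ (-4,-5),\ (-4,4),\ (-4,13),\\
(5,-14),\ (5,-5),\ (5,4),\ (14,-14),\ (14,-5).
\end{gather*}
Each pair satisfies the inequalities of Lemma~\ref{L2}. The ten forms are distinct Laurent monomials times $w^{-4}\Omega$, so they give ten independent classes in $F^2V^{(4)}$. Thus $V^{(4)}$ is of type $(2,0)$, and the polarization makes its monodromy unitary. Semisimplicity of a matrix is preserved by Galois conjugation.
\end{proof}

\section{Periods at the vertex}
The curves $v=0$ and $u=0$ in $S$ have parameters $u^3$ and $v^3$. Their strict transforms in $T_0$ meet $Z$ at two different points. Let $\xi=\partial/\partial(u^3)$ and $\eta=\partial/\partial(v^3)$ be their tangent vectors at these points.

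\begin{prop}\label{noncomm}
The operators $\theta_\xi$ and $\theta_\eta$ on $\gr_FV^{(1)}$ do not commute.
\end{prop}
\begin{proof}
Consider the forms
\[
\omega=u^3w^{-1}\Omega,\qquad\omega'=v^3w\prod(1-a_i)^{-1}\,\Omega .
\]
Lemma~\ref{L2} applies to them, with $(\gamma,\delta,\mu)=\frac19(-1,1,2)$ and $\frac19(1,-1,7)$. So over $S^\times$ they define sections of $F^2V^{(1)}$ and $F^2V^{(-1)}$.

Near $o$ we identify $V^{(\pm1)}$ with its stalk $\bigoplus_IH^2(U_I,\mc L^{\pm1})$. The component with index $I$ is detected by integration over compact twisted cycles in $U_I$. Such a cycle is carried to the nearby fibres by the product structure $W_I=G\times S$. By \eqref{unit}, $\omega/m_I$ and $\omega'/m'_I$ are regular relative forms on $\widetilde{\mc U}$ over $W_I$. Therefore
\[
[\omega]=\sum_Im_Ih_I,\qquad[\omega']=\sum_Im'_Ih'_I,
\]
where $h_I$ and $h'_I$ are holomorphic near $o\in S$, with values in $H^2(U_I,\mc L)$ and $H^2(U_I,\mc L^{-1})$. By continuity, these sections lie in $F^2$ on a neighbourhood of $Z$ in $T_0$. Put $e_I=h_I(o)$ and $e'_I=h'_I(o)$.

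The function $h_{23}$ depends only on $u^{27}$ and $u^{27}v^{54}$, and $h'_{14}$ only on $v^{27}$ and $u^{54}v^{27}$. So table \eqref{table} gives
\begin{align*}
[\omega]&=e_{23}+u^3e_{12}+O(u^6)&&\text{on }v=0,\\
[\omega]&=e_{23}&&\text{on }u=0,\\
[\omega']&=e'_{14}+v^3e'_{12}+O(v^6)&&\text{on }u=0.
\end{align*}
The Hodge filtration is constant along $Z$. With respect to it, $e_{23},e'_{14}\in F^2$, and $e_{12},e'_{12}\in F^1$ by Griffiths transversality. In the graded spaces,
\[
\theta_\xi e_{23}=e_{12},\qquad\theta_\eta e_{23}=0,\qquad\theta_\eta e'_{14}=e'_{12}.
\]
Since the pairing is flat,
\[
\langle[\theta_\xi,\theta_\eta]e_{23},e'_{14}\rangle=-\langle\theta_\eta e_{12},e'_{14}\rangle=\langle e_{12},e'_{12}\rangle .
\]

Finally, $U_{12}=(\PP^1\smallsetminus\{0,1,\infty\})^2$. The spaces $H^2(U_{12},\mc L^{\pm1})$ are one-dimensional and perfectly paired. Each of $e_{12}$ and $e'_{12}$ is a product of two classes $t^{b-1}(1-t)^{c-1}dt$, with $b=\pm1/9$, and with $c=7/9$ and $c=2/9$ respectively. The integral of this form over the Pochhammer contour is
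\[
(1-e^{2\pi ib})(1-e^{2\pi ic})\,\Gamma(b)\Gamma(c)/\Gamma(b+c),
\]
up to a root of unity. It is non-zero, as none of $b$, $c$, $b+c$ is an integer. So $e_{12}$ and $e'_{12}$ are non-zero, and $\langle e_{12},e'_{12}\rangle\ne0$.
\end{proof}

\chapter{Motives that are not smooth}

\section{Main theorems}

\begin{proof}[Proof of Theorem~\ref{intB}]
We saw in \S\ref{sec:hodge} that $M$ is dualizable and is a summand of $p_*\Q$. Consider the motives on $T_0$ whose complex Betti realization has locally constant cohomology sheaves, each irreducible constituent of which occurs in a smooth projective family over $T_0$. They form a thick subcategory. It contains the generators of $SmMot_{gm}(T_0)$, hence all smooth motives.

By Proposition~\ref{noncomm} and Lemma~\ref{const}, some constituent of $V^{(1)}$ does not commute along $Z$. By Corollary~\ref{obstruction}, $M$ is not in this subcategory.
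\end{proof}

\begin{proof}[Proof of Theorem~\ref{intA}]
The monodromy of $V_\Q$ preserves a lattice, since it does so over a dense open subset of $T_0$. Let $T_1\to T_0$ be a connected finite \'etale cover on which this lattice is trivial modulo $3$. Let $T$ be a smooth projective compactification of $T_1$ whose boundary has normal crossings.

The local monodromies at the boundary are quasi-unipotent \cite[\S4]{Sc}, and they are semisimple by Proposition~\ref{semisimple}. So they have finite order. Being congruent to $1$ modulo $3$, they are trivial. Thus $V^{(1)}$ extends to a variation of Hodge structure on $T$. Over a dense open set it is a summand of the cohomology of a smooth projective family of surfaces, so its constituents are of geometric origin.

The curve $Z$ is simply connected, so it lifts to $g:\PP^1\to T_1$, together with $\xi$ and $\eta$. By Proposition~\ref{noncomm} and Lemma~\ref{const}, some constituent $\mathbb V$ of $V^{(1)}$ on $T$ does not commute along $g$. By Corollary~\ref{obstruction}, it occurs in no smooth projective family over $T$.

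The commutator depends holomorphically on the two tangent vectors. So it is still non-zero for suitable vectors at two general points of $g(\PP^1)$. If $T'\to T$ is a birational morphism of smooth projective surfaces, then $g$ and these vectors lift to $T'$, and the conclusion holds on $T'$. Any smooth projective surface birational to $T$ has the same fundamental group and is dominated by such a $T'$, to which a family could be pulled back. This proves the last assertion.
\end{proof}

\begin{rem}
On the normal surface $S$ the failure is local. A smooth projective family over a Zariski neighbourhood of $o$ pulls back to a neighbourhood of $Z$, so it cannot contain $V^{(1)}$. The choice of the twisted cubic was suggested by the torsion in the K\"ahler differentials of its cone \cite{GR}. This torsion leaves room for a period map which satisfies Griffiths transversality generically, but not scheme-theoretically.
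\end{rem}

\section{Future directions}
Taking products with projective spaces gives examples in every dimension at least two. Our obstruction needs a complete rational curve together with normal directions. It therefore says nothing when the base is a curve or a regular local scheme, and there we do not know whether every dualizable rational motive is smooth.

Projectivity of the family enters through Theorem~\ref{seidel}, Proposition~\ref{lift} and the hard Lefschetz theorem. We do not know whether Theorem~\ref{intC} holds for smooth proper morphisms. It would also be interesting to know whether $\mathbb V$ occurs in a smooth projective family over some ramified cover of $T$.

\begin{thebibliography}{AMS}
\bibitem[AMS]{AMS} M. Abouzaid, M. McLean, I. Smith, \emph{Complex cobordism, Hamiltonian loops and global Kuranishi charts}, arXiv:2110.14320.
\bibitem[Ay]{Ay} J. Ayoub, \emph{Note sur les op\'erations de Grothendieck et la r\'ealisation de Betti}, J. Inst. Math. Jussieu 9 (2010).
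\bibitem[BPX]{BPX} S. Bai, D. Pomerleano, G. Xu, \emph{Cohomological splitting over rationally connected bases}, arXiv:2406.00931.
\bibitem[Ba1]{Ba1} A. Banerjee, \emph{Tensor structure on smooth motives}, arXiv:1004.1491.
\bibitem[Ba2]{Ba2} A. Banerjee, \emph{Tensor functor from smooth motives to motives over a base}, arXiv:1111.3718.
\bibitem[Bl]{Bl} S. Bloch, \emph{Semi-regularity and de Rham cohomology}, Invent. Math. 17 (1972).
\bibitem[Bo]{Bo} M. Bondarko, \emph{Differential graded motives: weight complex, weight filtrations and spectral sequences for realizations; Voevodsky versus Hanamura}, J. Inst. Math. Jussieu 8 (2009).
\bibitem[CK]{CK} I. Ciocan-Fontanine, M. Kapranov, \emph{Virtual fundamental classes via dg-manifolds}, Geom. Topol. 13 (2009).
\bibitem[CD]{CD} D.-C. Cisinski, F. D\'eglise, \emph{Triangulated categories of mixed motives}, Springer, 2019.
\bibitem[De1]{De1} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).
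\bibitem[De2]{De2} P. Deligne, \emph{Un th\'eor\`eme de finitude pour la monodromie}, in Discrete groups in geometry and analysis, Birkh\"auser, 1987.
\bibitem[DM]{DM} P. Deligne, G. D. Mostow, \emph{Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IH\'ES 63 (1986).
\bibitem[FG]{FG} B. Fantechi, L. G\"ottsche, \emph{Riemann--Roch theorems and elliptic genus for virtually smooth schemes}, Geom. Topol. 14 (2010).
\bibitem[FM]{FM} D. Fiorenza, M. Manetti, \emph{$L_\infty$ algebras, Cartan homotopies and period maps}, arXiv:math/0605297.
\bibitem[GKZ]{GKZ} I. Gelfand, M. Kapranov, A. Zelevinsky, \emph{Generalized Euler integrals and $A$-hypergeometric functions}, Adv. Math. 84 (1990).
\bibitem[GR]{GR} D. Greb, S. Rollenske, \emph{Torsion and cotorsion in the sheaf of K\"ahler differentials on some mild singularities}, Math. Res. Lett. 18 (2011).
\bibitem[Gri]{Gr} P. Griffiths, \emph{Periods of integrals on algebraic manifolds III}, Publ. Math. IH\'ES 38 (1970).
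\bibitem[HP]{HP} D. Halpern-Leistner, A. Preygel, \emph{Mapping stacks and categorical notions of properness}, Compos. Math. 159 (2023).
\bibitem[Il]{Il} L. Illusie, \emph{Complexe cotangent et d\'eformations I, II}, Lecture Notes in Math. 239 and 283.
\bibitem[Kh]{Kh} A. Khan, \emph{K-theory and G-theory of derived algebraic stacks}, Jpn. J. Math. 17 (2022).
\bibitem[KV]{KV} A. Kresch, A. Vistoli, \emph{On coverings of Deligne--Mumford stacks and surjectivity of the Brauer map}, Bull. London Math. Soc. 36 (2004).
\bibitem[LMP]{LMP} F. Lalonde, D. McDuff, L. Polterovich, \emph{Topological rigidity of Hamiltonian loops and quantum homology}, Invent. Math. 135 (1999).
\bibitem[Le]{Le} M. Levine, \emph{Smooth motives}, arXiv:0807.2265.
\bibitem[LT]{LT} J. Li, G. Tian, \emph{Comparison of the algebraic and the symplectic Gromov--Witten invariants}, Asian J. Math. 3 (1999).
\bibitem[Li]{Li} D. Litt, \emph{Motives, mapping class groups, and monodromy}, arXiv:2409.02234.
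\bibitem[Mc]{Mc} D. McDuff, \emph{Quantum homology of fibrations over $S^2$}, Internat. J. Math. 11 (2000).
\bibitem[Pr]{Pr} J. P. Pridham, \emph{Semiregularity as a consequence of Goodwillie's theorem}, Forum Math. Sigma 12 (2024).
\bibitem[Sc]{Sc} W. Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973).
\bibitem[STV]{STV} T. Sch\"urg, B. To\"en, G. Vezzosi, \emph{Derived algebraic geometry, determinants of perfect complexes, and applications to obstruction theories for maps and complexes}, J. reine angew. Math. 702 (2015).
\bibitem[Se]{Se} P. Seidel, \emph{$\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings}, Geom. Funct. Anal. 7 (1997).
\bibitem[Si]{Si} B. Siebert, \emph{Algebraic and symplectic Gromov--Witten invariants coincide}, Ann. Inst. Fourier 49 (1999).
\bibitem[To]{To} B. To\"en, \emph{Proper local complete intersection morphisms preserve perfect complexes}, arXiv:1210.2827.
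\bibitem[Tu]{Tu} S. Tubach, \emph{Artin motives in relative Nori and Voevodsky motives}, arXiv:2409.12841.
\end{thebibliography}

\end{document}
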